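\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{\mathbb{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cB{\mathcal{B}}
\newcommand\Dim{\mathcal{D}}
\DeclareMathOperator{\conv}{conv}

\title{Polytope graphs that skip dimensions:\\ Gr\"unbaum's interval conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that some graph is the graph of a $4$-polytope and of a $6$-polytope, but of no $5$-polytope.
This disproves Gr\"unbaum's conjecture from 1967 that the dimensions in which a given complex occurs
as the $k$-skeleton of a polytope form an interval. The number of gaps is unbounded already for graphs,
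and for every $k\ge1$ a gap can be arbitrarily long.

The polytopes arise by cutting small sets of vertices off the polars of cyclic polytopes.
Their graphs have a complete subgraph whose removal leaves many isolated vertices,
and in the missing dimensions these cannot all be accommodated.
\end{abstract}

\section{Introduction}

The \emph{polytopality range} $\Dim(G)$ of a graph $G$ is the set of all $d$ such that $G$ is isomorphic
to the graph of a convex $d$-polytope; the term is taken from \cite{PPS}.
More generally, for a $k$-dimensional complex $K$ let $\Dim(K)$ be the set of all $d$
such that $K$ is isomorphic to the $k$-skeleton of a $d$-polytope.

The range of a graph may consist of any single number $d\ge2$, as Klee \cite{Klee} showed in 1964 by looking at separators.
It may also be large. Cyclic polytopes show that the complete graph on $n\ge5$ vertices has range $\{4,\dots,n-1\}$,
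and the neighborly cubical polytopes of Joswig \& Ziegler \cite{JZ} show that the graph of the $m$-cube, $m\ge4$,
has range $\{4,\dots,m\}$. In his discussion of dimensional ambiguity, Gr\"unbaum \cite[Chap.~12]{Gr}
conjectured that no dimension is ever skipped:
\[
   d',d''\in\Dim(K)\ \text{ and }\ d'\le d\le d''\quad\Longrightarrow\quad d\in\Dim(K).
\]
To our knowledge this has remained open for every $k\ge1$.
See Bayer \cite{Bayer} for a survey, and Espenschied \cite{Esp} and Pfeifle, Pilaud \& Santos \cite{PPS}
for results on the ranges of particular graphs.

Here we show that the conjecture is false. It fails in the lowest possible dimension,
since a graph with $3$ in its range is planar and thus has no larger number in its range.

\begin{theorem}\label{thm:46}
There is a graph $G$ with $\Dim(G)=\{4,6\}$.
\end{theorem}

The same construction produces any number of gaps.

\begin{theorem}\label{thm:many}
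For every $r\ge1$ and all sufficiently large $m$ there is a graph $G$ with
\[
\Dim(G)=\{2m,\ 2m+2,\ 2m+4,\ \dots,\ 2m+2r\}.
\]
\end{theorem}

A second construction produces long gaps, and it refutes the conjecture for each $k$.

\begin{theorem}\label{thm:long}
For all $k,L\ge1$ there are a $k$-dimensional simplicial complex $K$ and numbers $d'<d''$ in $\Dim(K)$
such that none of $d''-L,\dots,d''-1$ lies in $\Dim(K)$.
\end{theorem}

All the polytopes that we construct are simplicial, while the non-existence statements cover arbitrary convex polytopes.

Combining neighborly polytopes with truncation is suggested by the work of Loiskekoski \& Ziegler \cite{LZ} on simple $4$-polytopes without small separators.
They start from a neighborly cubical polytope, which carries the graph of a polytope of higher dimension,
use a Gale evenness criterion to find the same cyclic order in every local piece, cut off vertices and edges,
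and finally bound how often any one edge is used.
We apply similar cuts to the polars of simplicial neighborly polytopes, in several dimensions at once,
and arrange that the resulting graphs agree.
Two further ideas are borrowed. The passage from separators to facets is Klee's \cite{Klee}.
Making more independent choices in the boundary of a cyclic polytope than there are polytopes
goes back to Kalai's construction of non-polytopal spheres \cite{Kalai};
for local choices in a join of paths see Nevo, Santos \& Wilson \cite{NSW}.

In Section~\ref{sec:construction} we define the graphs for Theorems~\ref{thm:46} and~\ref{thm:many}
and realize them in the even dimensions.
Section~\ref{sec:separators} contains the form of Klee's argument that we need.
In Section~\ref{sec:counting} we use it to exclude the odd dimensions, which completes the proofs of these two theorems.
Theorem~\ref{thm:long} is proved in Section~\ref{sec:long}.

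\section{Cyclic polytopes and truncations of their polars}\label{sec:construction}

\subsection{Cyclic polytopes}

For $n>d$ and real numbers $t_1<\dots<t_n$, the \emph{cyclic polytope} $C_d(n)$ is the convex hull of the points
$(t_i,t_i^2,\dots,t_i^d)$. It is simplicial, and we identify its faces with subsets of $[n]=\{1,\dots,n\}$.
Every set of at most $d/2$ vertices is a face.
By the Gale evenness criterion, the facets of $C_{2p}(n)$ are exactly the unions of $p$ disjoint pairs $\{i,i+1\}$,
taken modulo $n$ \cite[Sect.~4.7]{Gr}. So they correspond bijectively to the matchings with $p$ edges in the $n$-cycle.

The number $f(n,d)$ of facets of $C_d(n)$ is given by
\begin{equation}\label{eq:f}
f(n,2i)=\frac n{n-i}\binom{n-i}i,\qquad f(n,2i+1)=2\binom{n-i-1}i .
\end{equation}
By McMullen's Upper Bound Theorem \cite{McM}, no $d$-polytope with at most $n$ vertices has more facets.
For fixed $d$ this bound is $O(n^{\lfloor d/2\rfloor})$.

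\subsection{Cutting off sets of vertices}\label{subsec:cutting}

Let $\cS$ be a family of subsets of $[n]$. We take a new vertex $z_S$ for each $S\in\cS$, and define $K_k(n,\cS)$
to be the simplicial complex whose faces are
\begin{compactitem}
\item the sets $\sigma\subseteq[n]$ with $|\sigma|\le k+1$, and
\item the sets $\sigma\cup\{z_S\}$ with $\sigma\subseteq S\in\cS$ and $|\sigma|\le k$.
\end{compactitem}
Its graph $G(n,\cS)=K_1(n,\cS)$ consists of a complete graph on $[n]$ and the pairwise non-adjacent vertices $z_S$,
where $z_S$ has neighborhood $S$. All our examples are of this form.

To realize them we pass from $C=C_d(n)$ to its polar $C^*$, which is simple.
We identify the facets of $C$ with the vertices of $C^*$; two of them are adjacent if they share $d-1$ elements.
A face $\sigma$ of $C$ corresponds to a face $\sigma^*$ of dimension $d-|\sigma|$, whose vertices are the facets that contain~$\sigma$.

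Fix a \emph{mark} in the relative interior of each edge of $C^*$.
A non-empty set $X$ of vertices of a face $\Phi$ of $C^*$ is \emph{removable in $\Phi$} if some affine function is
\begin{compactitem}
\item positive on $X$,
\item negative at all other vertices of $\Phi$, and
\item negative at the marks of all edges of $\Phi$ with exactly one end in $X$.
\end{compactitem}
In this case $X$ is also removable in $C^*$: Subtract a large multiple of an affine function
that vanishes on $\Phi$ and is positive on $C^*\setminus\Phi$. So we may just say \emph{removable}.

\begin{lemma}\label{lem:cut}
Let $k\ge1$ and $n>d\ge2k+2$. Suppose that for each $S\in\cS$ there is a removable set $X_S$ of facets of $C_d(n)$ such that
\begin{compactenum}[\rm(a)]
\item the sets $X_S$ are pairwise disjoint,
\item all facets in $X_S$ are subsets of $S$, and each subset of $S$ of size at most $k$ lies in one of them,
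\item no $X_S$ contains all vertices of a face $\sigma^*$ with $|\sigma|\le k+1$.
\end{compactenum}
Then $K_k(n,\cS)$ is the $k$-skeleton of a simplicial $d$-polytope.
\end{lemma}

\begin{proof}
Let $h_S$ be a function that shows that $X_S$ is removable in $C^*$.
We claim that the \emph{caps} $C^*\cap\{h_S\ge0\}$ are pairwise disjoint.
For $S\ne T$, the maximum of $\min(h_S,h_T)$ on $C^*$ is attained at a vertex of
$C^*\cap\{h_S\le h_T\}$ or of $C^*\cap\{h_S\ge h_T\}$, and hence on an edge of $C^*$.
So if the two caps meet, then they meet on an edge. This edge has an end in $X_S$ and an end in $X_T$,
which are distinct by (a). Both functions are negative at its mark,
so the two caps meet the edge on different sides of the mark. This is a contradiction.

Now let $P^*$ be the part of $C^*$ where all $h_S$ are at most $0$.
For $|\sigma|\le k+1$, the face $\sigma^*$ is not contained in a single cap, by (c).
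As it is connected, it is not covered by the disjoint closed caps, so what remains of it has the same dimension.
In particular $P^*$ is $d$-dimensional. The cutting hyperplanes avoid the vertices of $C^*$ and do not meet each other in $C^*$.
Thus $P^*$ is simple, and it has pairwise disjoint new facets, one for each $S$.
The new facet for $S$ meets $\sigma^*$ if and only if $\sigma^*$ has vertices both inside and outside $X_S$.
For $|\sigma|\le k$ this means $\sigma\subseteq S$, by (b) and (c).
Hence a polar of $P^*$ has the $k$-skeleton $K_k(n,\cS)$.
\end{proof}

\subsection{Blocks, cells, and ports}\label{subsec:ports}

Fix integers $m>r\ge1$. Let $q>m$ be large and $n=6q$.
We divide $[n]$ into $q$ \emph{blocks} of six consecutive numbers.
A \emph{cell} is a union of $m$ blocks, so the number of cells is
\[
M=\binom qm=\Theta(q^m).
\]
A \emph{port} of a cell is a subset that consists of four consecutive numbers from each of $r$ of its blocks,
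and of two consecutive numbers from each of the other $m-r$ blocks.
We refer to the $r$ sets of four numbers as the \emph{runs} of the port.
Every port has $2m+2r$ elements, and every cell has
\begin{equation}\label{eq:ports}
\binom mr\,3^r\,5^{m-r}
\end{equation}
ports. A \emph{selection} is a family $\cS$ that consists of one port from each cell.

The case $m=2$, $r=1$ is the one needed for Theorem~\ref{thm:46}.
There a port has the form $\{c,c+1\}\cup\{a,a+1,a+2,a+3\}$.
It is a facet of $C_6(n)$, and it is also the vertex set of three consecutive tetrahedra around the edge $\{c,c+1\}$ of $C_4(n)$.

\subsection{Realizations in the even dimensions}

\begin{lemma}\label{lem:even}
For every selection $\cS$, the range of $G(n,\cS)$ contains $2m,2m+2,\dots,2m+2r$.
\end{lemma}

\begin{proof}
Let $d=2m+2r-2s$ with $0\le s\le r$, and choose the marks arbitrarily.
Given $S\in\cS$, we pick $s$ of its runs and shrink each of them from $\{a,a+1,a+2,a+3\}$ to its middle pair $\{a+1,a+2\}$.
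This yields a facet $F$ of $C_d(n)$. Let $\tau$ be $F$ without these $s$ middle pairs.
The face $\tau^*$ is a simple $2s$-polytope. The $2s$ neighbors of $F$ in $\tau^*$ arise by replacing one of the middle pairs
by $\{a,a+1\}$ or by $\{a+2,a+3\}$. Let $X_S$ consist of $F$ and these neighbors.

This set is removable in $\tau^*$. For $s=0$ there is nothing to show.
Otherwise let $H$ be the hyperplane through the $2s$ neighbors in the affine hull of $\tau^*$.
Each vertex of $\tau^*$ that is not in $X_S$ lies in the cone spanned by the edges at $F$, but not in the simplex $\conv X_S$.
So $H$ strictly separates it from $F$.
An edge of $\tau^*$ that leaves $X_S$ runs from $H$ to such a vertex, so its mark is strictly separated from $F$ as well.
It remains to move $H$ slightly away from $F$.

We check the conditions of Lemma~\ref{lem:cut} for $k=1$.
A facet in $X_S$ meets exactly the blocks of the cell of $S$, which gives (a).
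The union of the facets in $X_S$ is $S$, which is (b).
Any two of the $2s$ neighbors share only $d-2$ elements, so $X_S$ induces a star in the graph of $C^*$.
On the other hand, $\sigma^*$ has dimension at least $2$ for $|\sigma|\le2$, so its graph contains a cycle. This gives (c).
\end{proof}

\section{Separators and facets}\label{sec:separators}

\subsection{Klee's argument}

Removing the set $[n]$ from $G(n,\cS)$ leaves $|\cS|$ components.
Klee \cite{Klee} showed that in the graph of a $d$-polytope each such component needs its own facet
of the convex hull of the separator. We have to keep track of which facets these are.

\begin{lemma}\label{lem:klee}
Let $|\cS|\ge3$, and let $G(n,\cS)$ be the graph of a $d$-polytope.
Then there are a simplicial $d$-polytope $Q$ with vertex set $[n]$ and pairwise disjoint sets $\cB_S$ of facets of $Q$, for $S\in\cS$,
such that the union of the facets in $\cB_S$ is $S$, and
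\[
|\cB_S|\ \ge\ |S|-d+1\ \ge\ 1 .
\]
\end{lemma}

\begin{proof}
We use the following standard fact. If an affine function on a polytope is not maximal at a vertex,
then it is larger at one of the neighbors. Consequently the vertices in any open halfspace induce a connected subgraph.

Let $P\subset\R^d$ be the given polytope, and let $Q_0$ be the convex hull of its vertices in $[n]$.
As the $z_S$ are pairwise non-adjacent, an open halfspace that misses $Q_0$ contains at most one of them.
If $Q_0$ were contained in a hyperplane, then no $z_S$ could lie on this hyperplane, since the edges at $z_S$ span $\R^d$.
This would give $|\cS|\le2$. So $Q_0$ is a $d$-polytope.

Let $\mathcal V_S$ be the set of facets of $Q_0$ that $z_S$ lies beyond. By the above, these sets are pairwise disjoint.
If $v$ is a vertex of a facet in $\mathcal V_S$, then $v$ has a neighbor in $P$ beyond that facet.
This neighbor must be $z_S$, so $v\in S$.
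Conversely, if $v\in S$, then the edge from $v$ to $z_S$ meets $Q_0$ only in $v$,
so $z_S$ lies beyond some facet that contains $v$. Thus the vertices of the facets in $\mathcal V_S$ form exactly the set $S$.
Moreover, $\mathcal V_S$ is connected through ridges, by the standard fact applied to the polar of $Q_0$.

By pulling the vertices of $Q_0$ \cite[Sect.~5.2]{Gr} we get a simplicial polytope $Q$ whose boundary complex
is isomorphic to a triangulation of the boundary complex of $Q_0$ without new vertices.
Let $\cB_S$ consist of the $(d-1)$-simplices that triangulate the facets in $\mathcal V_S$.
These sets are disjoint, and $\cB_S$ is connected through ridges and has union $S$.
So we can list $\cB_S$ in such a way that the first simplex has $d$ vertices and each later one adds at most one vertex.
This gives $|S|\le d+|\cB_S|-1$. Finally $|S|\ge d$, since $|S|$ is the degree of $z_S$.
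\end{proof}

\subsection{Relating facets and ports}

We return to the setting of Section~\ref{subsec:ports}. Let $Q$ be a simplicial polytope with vertex set $[n]$.
We call a facet of $Q$ \emph{spread} if it lies in a cell and has at least two vertices in each of the $m$ blocks of that cell.
A port is \emph{supported} by $Q$ if it contains at least two spread facets. Put
\[
b=2\cdot2^{6(m-1)}\binom q{m-1}=O(q^{m-1}).
\]

\begin{lemma}\label{lem:supported}
Let $\cS$ be a selection, and let $d<2m+2r$ be in the range of $G(n,\cS)$.
Then some simplicial $d$-polytope with vertex set $[n]$ supports all but at most $b$ of the ports in $\cS$.
\end{lemma}

\begin{proof}
Take $Q$ and the sets $\cB_S$ from Lemma~\ref{lem:klee}.
If a facet lies in a cell but is not spread, then it has at most one vertex in one of the blocks of the cell,
so one of its ridges lies in a union of $m-1$ blocks. There are at most $b/2$ such ridges, and each lies in two facets.
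So there are at most $b$ such facets.
Since $|\cB_S|\ge2$, each unsupported $S\in\cS$ has one of them in $\cB_S$, and the sets $\cB_S$ are disjoint.
\end{proof}

\section{Counting supported ports}\label{sec:counting}

We now show that a simplicial polytope $Q$ of odd dimension $d$, with $2m<d<2m+2r$,
supports at most $5/6$ of the ports of any one cell. We do this first for $m=2$, $r=1$, and then for fixed $r$ and large $m$.

\subsection{Dimension five}\label{subsec:five}

Let $m=2$, $r=1$, and $d=5$, and fix a cell. By \eqref{eq:ports} it has $30$ ports.
Call a subset of the cell a \emph{square} if it consists of two consecutive numbers from each of the two blocks.
There are $25$ squares. A square that lies in a facet of $Q$ is a ridge, so it lies in exactly two facets.
Hence there are at most $50$ incidences between squares and facets.

A spread facet that lies in a port consists of the pair of the port and of three numbers from its run. There are two cases:
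\begin{compactitem}
\item If the three numbers are consecutive, then the facet contains two squares and lies in at most two ports.
\item Otherwise they include both ends of the run, and the facet contains one square and lies in only one port.
\end{compactitem}
So there are also at most $50$ incidences between the ports of the cell and spread facets.
A supported port takes part in at least two of them. Thus at most $25$ of the $30$ ports are supported.

\subsection{Higher odd dimensions}\label{subsec:odd}

Now let $r$ be fixed and $d=2m+j$, where $j$ is odd and $1\le j<2r$.
In this subsection, the implied constants depend only on $r$.

Fix a cell, and let $F$ be a spread facet that lies in one of its ports.
Call a block \emph{loose} if $F$ has exactly two vertices in it and these are not consecutive,
and \emph{heavy} if $F$ has three or four vertices in it.
As $j$ is odd, at least $(j+1)/2$ blocks are heavy. Let $u$ be the number of loose blocks.
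Every port that contains $F$ has a run in each loose block and in each heavy block.
So $u\le r-(j+1)/2$, and since such a port is determined by its runs, $F$ lies in at most
\begin{equation}\label{eq:load}
3^r\,m^{\,r-u-(j+1)/2}
\end{equation}
ports.

Next we count these facets for given $u$. Any three out of four consecutive numbers include two consecutive ones.
Hence $F$ has a face $\sigma$ with two vertices in each block of the cell, which are consecutive except in the $u$ loose blocks.
A block contains $5$ consecutive and $10$ other pairs, so there are at most $m^u\,10^u\,5^{m-u}$ possibilities for $\sigma$.
The facets of $Q$ that contain $\sigma$ and lie in the cell correspond to facets of the quotient $Q/\sigma$,
a simplicial $j$-polytope, whose vertices belong to a given set of at most $4m$ vertices.
If there is more than one such facet, then they are all facets of the convex hull of this set.
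By the Upper Bound Theorem there are $O(m^{(j-1)/2})$ of them.

Multiplying by \eqref{eq:load} and summing over $u$, we find that the cell has
\[
\sum_u O\big(5^m\,m^u\cdot m^{(j-1)/2}\cdot m^{\,r-u-(j+1)/2}\big)=O\big(5^m\,m^{r-1}\big)
\]
supported ports. By \eqref{eq:ports} this is a fraction $O(1/m)$ of all its ports, which is less than $5/6$ for large $m$.

\subsection{Putting the pieces together}

Let $(m,r)=(2,1)$, or let $r$ be arbitrary and $m>r$ large enough for Section~\ref{subsec:odd}.
We keep $m$ and $r$ fixed and let $q$ grow. Choose a selection $\cS$ at random,
by picking a port in each cell uniformly and independently, and let $G=G(n,\cS)$.

The range of $G$ contains $2m,2m+2,\dots,2m+2r$, by Lemma~\ref{lem:even}.
It contains no larger number, since $G$ has vertices of degree $2m+2r$.
For $d<2m$, Lemma~\ref{lem:klee} would give $M\le f(n,d)=O(q^{m-1})$, which is false for large $q$.

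There remain the $r$ odd values of $d$ between $2m$ and $2m+2r$.
For a fixed simplicial $d$-polytope with vertex set $[n]$, each port in $\cS$ is supported with probability at most $5/6$.
So the probability that all but at most $b$ of them are supported is at most $\binom Mb(5/6)^{M-b}$.
This event depends only on the labeled combinatorial type of the polytope.
By a theorem of Goodman \& Pollack \cite{GP} (see also Alon \cite{Alon}),
for fixed $d$ there are only $2^{O(n\log n)}$ combinatorial types of simplicial $d$-polytopes with $n$ labeled vertices.
With Lemma~\ref{lem:supported} we obtain
\[
\Pr\big[d\in\Dim(G)\big]\ \le\ 2^{O(q\log q)}\,M^b\,\Big(\frac56\Big)^{M-b}
\ =\ 2^{O(q^{m-1}\log q)}\,\Big(\frac56\Big)^{\binom qm},
\]
which tends to $0$. Thus $\Dim(G)=\{2m,2m+2,\dots,2m+2r\}$ with probability tending to $1$.
This proves Theorems~\ref{thm:46} and~\ref{thm:many}.\hfill\qed

\section{Long gaps and higher skeleta}\label{sec:long}

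For Theorem~\ref{thm:long} we let $\cS$ consist of most of the facets of a single cyclic polytope.
Its dimension lies just past the point where $f(n,d)$, as a function of even $d$, starts to decrease.
Slightly lower dimensions then offer too few facets for Lemma~\ref{lem:klee}, while somewhat lower ones offer enough.

\subsection{Defining the family}

Given $k$ and $L$, put $x=(3/2)^{1/L}$, and choose $w>k$ such that
\[
(2w)^k\,x^{k-w}\le\tfrac1{10}.
\]
Let $q$ be large and even, and now let $n=2wq$. We divide $[n]$ into $q$ \emph{windows} of $2w$ consecutive numbers.
Let $a_i$ be the number of matchings with $i$ edges in the $n$-cycle, and choose $p$ such that $a_px^p$ is maximal.
With $Z=\sum_i a_ix^i$ we have
\begin{equation}\label{eq:max}
a_i\le x^{p-i}a_p\ \text{ for all } i,\qquad\text{and}\qquad n\,a_px^p\ \ge\ Z\ \ge\ (1+x)^{n/2}.
\end{equation}
As $a_p\le n^p$ and $a_{n/2}=2$, it follows that $p$ tends to infinity with $q$, and that $2p<n$ for large~$q$.

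A window is \emph{special} for a matching if no edge of the matching has exactly one end in the window,
and the window contains exactly $k$ or exactly $w$ edges. In the second case it is \emph{full}.
Let $\cS$ be the family of those facets of $C_{2p}(n)$ whose matching has a special window, the first of which is full.

\begin{lemma}\label{lem:most}
For large $q$ we have $|\cS|\ge\frac45a_p$.
\end{lemma}

\begin{proof}
Consider the matchings with $p$ edges whose first special window contains $k$ edges.
Making this window full yields a matching with $p+w-k$ edges that has the same first special window.
This map is at most $(2w)^k$-to-one, so there are at most $(2w)^ka_{p+w-k}\le a_p/10$ such matchings.

To count the matchings without a special window, pick a random matching, where one with $i$ edges has probability $x^i/Z$.
Whether a window is special depends only on the $2w+1$ edges of the cycle that touch it.
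Given the state of all other edges, it is full with probability at least $\delta=(1+x)^{-2w-1}$.
No edge touches two of the odd-numbered windows, so the probability that no window is special is at most $(1-\delta)^{q/2}$.
By \eqref{eq:max}, at most $n(1-\delta)^{q/2}a_p$ matchings with $p$ edges have no special window.
For large $q$ this is less than $a_p/10$.
\end{proof}

\subsection{Two realizations}

We claim that $K=K_k(n,\cS)$ is the $k$-skeleton of polytopes of the dimensions
\[
d''=2p\qquad\text{and}\qquad d'=2(p-w+k).
\]
For $d''$ this follows from Lemma~\ref{lem:cut} with $X_S=\{S\}$.

For $d'$, let $J$ be the first special window of $S\in\cS$, and let $\tau=S\setminus J$, which is a union of $p-w$ disjoint pairs.
Let $X_S$ be the set of facets $F$ of $C=C_{d'}(n)$ with $\tau\subseteq F\subseteq S$.
We use the parameters $t_i=\nu+\varepsilon\mu$ if $i$ is the $\mu$-th number in the $\nu$-th window, where $0<\varepsilon\le1/(4w)$ is small.

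The affine functions on $\R^{d'}$ correspond to the polynomials of degree at most $d'$.
A facet $F$ is defined by $g_F=\pm\prod_{i\in F}(t-t_i)$, with the sign that makes it nonnegative at all $t_i$.
The polar $C^*$ is a cross-section of the cone spanned by the $g_F$,
so that linear functionals on polynomials restrict to affine functions on $C^*$.
We put the mark of the edge between $F$ and $F'$ on the ray through $g_F+g_{F'}$.

As $\tau$ is a union of pairs, we can choose the sign of $g_\tau=\pm\prod_{i\in\tau}(t-t_i)$
such that $g_\tau(t_i)>0$ for all $i\notin\tau$.
For a facet $F\supseteq\tau$, the polynomial $\bar g_F=g_F/g_\tau$ has degree $2k$ and leading coefficient $\pm1$,
and it is nonnegative at these $t_i$.
If $F\in X_S$, then all its roots lie on the same side of any $t_i$ with $i\notin S$, so its leading coefficient is $+1$.
Nonnegativity on $J$ then forces $F\setminus\tau$ to be a union of $k$ disjoint consecutive pairs in $J$.
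Conversely, any $k$ such pairs give a facet in $X_S$.

For a polynomial $g$ of degree at most $2k$, with coefficient $c(g)$ at $t^{2k}$, let
\[
h(g)=\eta\,c(g)-\sum_{i\in J}g(t_i),\qquad\text{where }\ \eta=\tfrac15\varepsilon^{2k-1}.
\]
For $F\in X_S$ the sum lies between $0$ and $2w(2w\varepsilon)^{2k}$, so $0<h(\bar g_F)\le\eta$ if $\varepsilon$ is small.
For any other facet $F'\supseteq\tau$, some root of $\bar g_{F'}$ belongs to a different window.
Since $w>k$, there is an $i\in J\setminus F'$, and it satisfies $\bar g_{F'}(t_i)\ge\frac12\varepsilon^{2k-1}$.
Hence $h(\bar g_{F'})<-\eta$ and $h(\bar g_F+\bar g_{F'})<0$. So $X_S$ is removable in $\tau^*$.

It remains to check the conditions of Lemma~\ref{lem:cut}.
For $F\in X_S$, the first special window of $F$ is again $J$, so $F$ determines $S=F\cup J$. This gives (a).
Any $k$ numbers in $J$ are covered by $k$ of the $w$ pairs of the perfect matching of $J$, which gives (b).
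A face is the intersection of the facets that contain it. So if all vertices of $\sigma^*$ lie in $X_S$, then $\sigma\supseteq\tau$,
and $|\sigma|\ge2p-2w>k+1$ for large $q$. This gives (c).

\subsection{The missing dimensions}

From \eqref{eq:f} we get
\[
\frac{a_i}{f(n,2i+1)}=\frac n{2(n-2i)},\qquad
\frac{a_{i+1}}{f(n,2i+1)}=1+\frac{n(n-4i-3)+2(i+1)^2}{2(i+1)(n-i-1)} .
\]
Since $n$ is divisible by $4$, either $n\le4i$ or $n\ge4i+4$. Thus $f(n,2i+1)\le\max(a_i,a_{i+1})$.
Together with $f(n,2i)=a_i$ and \eqref{eq:max}, this yields
\[
f(n,d)\ \le\ x^La_p\ =\ \tfrac32a_p\qquad\text{for }\ 2p-L\le d<2p .
\]
Suppose that such a $d$ lies in $\Dim(K)$. Then $G(n,\cS)$ is the graph of a $d$-polytope, and Lemma~\ref{lem:klee}
provides a $d$-polytope with $n$ vertices and at least $2|\cS|$ facets.
By Lemma~\ref{lem:most} these are at least $\frac85a_p>f(n,d)$ facets, which contradicts the Upper Bound Theorem.
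This proves Theorem~\ref{thm:long}.\hfill\qed

\section{Closing comments}

The complexes of Section~\ref{sec:long} are explicit. For Theorem~\ref{thm:46}, almost every selection works,
but we do not have an explicit one, and we have not tried to make the graph small.

We do not know which finite sets of integers $d\ge4$ occur as polytopality ranges.
For instance, is there a graph with range $\{4,d\}$ for every $d\ge6$?
Our graphs have vertices of very large degree, so it also remains open whether the range of the graph
of a \emph{simple} polytope can have a gap.

\end{document}
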